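# Function Fields of Noncommutative Surfaces over $\overline{\mathbb F}_p$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that a noetherian connected graded domain of Gelfand–Kirillov dimension three over $\overline{\mathbb F}_p$ has a function field which is finite over its centre, provided the Hilbert functions of its modules are quasi-polynomials with a common period. This establishes Artin's conjectured birational classification over $\overline{\mathbb F}_p$ for every surface whose coordinate ring is a factor of a noetherian connected graded algebra of finite global dimension.

## 1 Introduction.

Let $p$ be a prime and let $k=\overline{\mathbb F}_p$. A graded $k$-algebra $A=\bigoplus_{n\ge 0}A_n$ is *connected* if $A_0=k$. When $A$ is a (left and right) noetherian domain, its *function field* is the division algebra

$$D(A)=\{ab^{-1}\mid a,b\in A_n,\ b\neq 0,\ n\geq 0\}.$$

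Such domains of Gelfand–Kirillov dimension $3$ are the coordinate rings of noncommutative projective surfaces. We consider those with the following property.

**(H)** *There is an integer $s\geq1$ such that, for every finitely generated graded left or right $A$-module $M$, the function $n\mapsto\dim M_n$ is eventually polynomial on each residue class modulo $s$.*

Every graded factor of a noetherian connected graded algebra of finite global dimension satisfies (H). We know of no noetherian connected graded algebra which fails it.

In [Ar], Artin proposed a list of all function fields of noncommutative surfaces (see also [SV]). Besides division algebras finite over their centres, it contains the function fields of the three-dimensional Sklyanin algebras and the quotient rings of Ore extensions of function fields in one variable. Over $k$, points of elliptic curves are torsion, automorphisms of curves have finite order, and derivations kill $p$th powers. Every member of the list is therefore finite over its centre, and over $k$ the conjecture says exactly that $D(A)$ is finite over its centre.

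In dimension two the corresponding statement is due to Artin and Stafford [AS1], [AS2], and Smoktunowicz [Sm] excluded dimensions strictly between two and three. In dimension three, the regular algebras generated in degree one are covered by [ATV]. Bell [B2] treated filtered deformations of commutative surfaces in positive characteristic. In both of these cases a commutative curve on the surface is available from the outset.

We prove that $D(A)$ is finite over its centre whenever (H) holds (Theorem 6.5). We do not assume that $A$ has point modules, normal elements or a dualizing complex. We have not been able to remove (H), and we make no claim about Artin's conjecture over other fields.

The main step produces, in a module of dimension two, infinitely many vectors killed by elements of one fixed degree. Their model is the sequence of orthogonal polynomials of a semiclassical functional, which by an observation going back to Laguerre satisfy differential equations of bounded size. Over a finite field the equations must repeat, and repetitions give endomorphisms. The last step, from infinitely many divisors to a polynomial identity, is an analogue of a theorem of Bell [B1] on algebras of quadratic growth.

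Sections 2 and 3 set up modules of small growth and their endomorphism rings. Section 4 passes to a finite field, and Section 5 contains the main step. The theorem is proved in Section 6, and Section 7 lists algebras to which it applies.

## 2 Modules of small growth.

**2.1.** Until Section 7, $A$ is a noetherian connected graded domain over $k$ of Gelfand–Kirillov dimension $3$ which satisfies (H). Replacing $s$ by a multiple, we assume $A_s\ne0$.

Modules and ideals are graded, and elements are homogeneous. Homomorphisms are homogeneous of arbitrary degree and are written on the left. Modules are right modules unless we say otherwise. All statements have left-handed versions.

Being noetherian and connected graded, $A$ is finitely presented, so we may fix a form of $A$ over a finite field $F_0$. A field $F$ is *admissible* if it is a finite extension of $F_0$ in $k$, or an arbitrary extension of $k$. We write $B=A_F$ for the corresponding $F$-algebra and $B_+$ for its augmentation ideal.

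**Lemma 2.2.** *The algebra $B$ is a domain, has the ascending chain condition on graded left and right ideals, and satisfies* (H) *with the same $s$.*

**Proof.** For finite $F$, extend scalars to $k$. For $F\supseteq k$ we use the specialization argument of [ASZ, Thm. 5.1]. Since $k$ is algebraically closed, $F$ has a valuation ring $\mathcal O\supseteq k$ with residue field $k$. Send a subspace $U\subseteq B_n$ to the image of $U\cap(A_n\otimes\mathcal O)$ in $A_n$. This preserves dimensions, inclusions and one-sided ideals. The chain condition follows, as does (H) for cyclic modules, and hence for all finitely generated ones. Every nonzero element of $B$ has a scalar multiple with nonzero reduction, so $B$ is a domain. $\square$

**2.3.** A graded vector space is *bounded* if its components have bounded dimension. Bounded modules are understood to be finitely generated. A finitely generated module $M$ is *small* if $\dim M_n=O(n)$. For small $M$, the nonnegative integer

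$$e(M)=\sum_{i=1}^s(\dim M_{n+s+i}-\dim M_{n+i})\qquad(n\gg0)$$

is independent of $n$. It is additive on exact sequences and vanishes exactly when $M$ is bounded.

A *test element* is a nonzero element of $B$ whose degree is a positive multiple of $s$. Since $B$ is a domain of dimension $3$, $\dim B_m$ grows quadratically along the multiples $m$ of $s$. There is a constant $\gamma>0$ such that, for every test element $b$, the module $B/bB$ is small and

$$e(B/bB)=\gamma\deg b. \tag{1}$$

In particular $B/I$ is small for every nonzero ideal $I$.

If $c$ is a test element of degree $m$, then

$$\dim\ker(c|M_n)-\dim(M/Mc)_{n+m}=\dim M_n-\dim M_{n+m}. \tag{2}$$

The right side is bounded if $M$ is small, and it is eventually zero if $M$ is bounded. Thus, on a small module, $c$ has bounded kernel if and only if it has bounded cokernel.

**2.4.** We will choose test elements as follows. Every nonzero graded ideal of a prime noetherian graded ring contains a homogeneous regular element [GS]. Given pairwise incomparable primes $P_1,\dots,P_r\neq B_+$, take $c_i\in B_+\cap\bigcap_{j\neq i}P_j$ regular modulo $P_i$. A sum of suitable powers of the $c_i$ is a test element regular modulo every $P_i$.

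A finitely generated module killed by a nonzero ideal $I$ has a finite filtration by quotients of shifts of modules $B/P$, with $P$ minimal over $I$. So a test element has bounded cokernel on it as soon as it has bounded cokernel on each such $B/P$. By (2), this holds if the element is regular modulo those $P$ for which $B/P$ is unbounded.

Consequently, some test element has bounded cokernel on all finitely generated left and right modules killed by $I$. If $B/I$ is bounded, the same argument gives a test element for which these cokernels are finite-dimensional.

## 3 Curves and their endomorphisms.

**3.1.** A *curve* is a small unbounded module all of whose proper quotients are bounded. Nonzero submodules of a curve are curves, and any two of them have nonzero intersection. Every small unbounded module has a curve as a quotient. By induction on $e$, every small module has a finite filtration whose factors are curves or bounded modules.

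Let $M$ be a curve with graded injective hull $E(M)$, and let $\overline M$ be the sum of all curves in $E(M)$. Every nonzero finitely generated submodule of $\overline M$ is a curve. Hence a nonzero map from a submodule of $\overline M$ to $\overline M$ is injective. It extends to an automorphism of the indecomposable injective $E(M)$, and so, uniquely, to an automorphism of $\overline M$. The endomorphisms of $\overline M$ therefore span a graded division ring

$$\Delta=\Delta(M)=\bigoplus_{n\in\mathbb Z}\Delta_n .$$

It does not change when $M$ is replaced by a nonzero submodule.

Let $\mathcal C$ be the quotient of the category of small modules, with degree-preserving maps, by the bounded modules. An object $X$ has length at most $e(X)$ in $\mathcal C$. Curves are simple objects, and $\Delta_n=\operatorname{Hom}_{\mathcal C}(M,M(n))$. Counting simple quotients of $B/bB$ gives the following.

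**Lemma 3.2.** *Let $b$ be a test element, and let $M_1,\dots,M_r$ be curves, no two of which are isomorphic in $\mathcal C$ up to shift. Then*

$$\sum_{i}\dim_{\Delta(M_i)}\ker(b|\overline{M_i})\le\gamma\deg b .$$

**Proposition 3.3.** *Let $F$ be algebraically closed, let $M$ be a curve, and let $y\in\Delta_0\setminus F$.*

(i) *The module $F(y)M\subseteq\overline M$ is bounded over $F(y)$, and $\dim_{F(y)}\Delta_0<\infty$.*

(ii) *If also $\Delta\ne\Delta_0$, then $M$ has a nonzero submodule $M'$ with $\dim_\Delta\Delta M'<\infty$. The annihilator of $M'$ is nonzero.*

**Proof.** (i) The element $y$ is transcendental over $F$, and $N=F(y)M$ is a finitely generated $A_{F(y)}$-module. For $r\geq1$ put $U=\bigcap_{0\le i<r}y^{-i}M\neq0$. If $v_1,\dots,v_j\in U_n$ are independent over $F(y)$, then the $rj$ vectors $y^iv_h\in M_n$ are independent over $F$. Hence

$$\dim_{F(y)}N_n\le\frac1r\dim M_n+\dim(M/U)_n .$$

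The last term is bounded and $r$ is arbitrary, so $\dim_{F(y)}N_n=o(n)$. By (H) over $F(y)$, the module $N$ is bounded.

If $\delta_1,\dots,\delta_r\in\Delta_0$ are left independent over $F(y)$, choose $0\ne v\in\bigcap_i\delta_i^{-1}M$. The vectors $\delta_iv$ are independent over $F(y)$ and lie in one component of $N$. This bounds $r$.

(ii) Choose $0\neq M'\subseteq M$ minimizing the eventual value of $\sum_{i=1}^s\dim_{F(y)}F(y)M'_{n+i}$. Then $F(y)U_n=F(y)M'_n$ for $n\gg0$ whenever $0\ne U\subseteq M'$. Take $0\neq z\in\Delta_l$ with $l>0$, and put $U=M'\cap zM'$. We obtain $M'_n\subseteq\Delta M'_{n-l}$ for $n\gg0$. So finitely many vectors of $M'$ span $\Delta M'$ over $\Delta$.

Acting on these vectors embeds $B/\operatorname{ann}M'$ in a finite sum of shifts of $M'$. As $B$ is not small, $\operatorname{ann}M'\ne0$. $\square$

## 4 Modules over a finite field.

In this section $F$ is finite. Every finitely generated $A$-module is finitely presented, and hence is defined over such a field.

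**Proposition 4.1.** *If $R$ is a bounded $B$-module, then $B/\operatorname{ann}R$ is bounded. If moreover $R$ has no nonzero finite-dimensional submodule, then $R$ has an injective endomorphism of positive degree.*

**Proof.** Present $B$ by generators $x_i$ and relations $r_j$ of degree at most $g$. Since $\operatorname{Tor}_0^B(R,F)$ and $\operatorname{Tor}_1^B(R,F)$ are finite-dimensional, the sequence

$$\bigoplus_jR_{n-\deg r_j}\longrightarrow\bigoplus_iR_{n-\deg x_i}\longrightarrow R_n\longrightarrow0$$

is exact for $n\gg0$. Thus $g$ consecutive components of high degree, with the action of the $x_i$ among them, determine the module from there on. Up to isomorphism there are only finitely many such data. Hence, for some $n$ and some $l>0$, there is an isomorphism $z:R_{\ge n}\to R_{\ge n+l}$ of degree $l$.

It follows that $R'=R_{\ge n}$ is free of finite rank over $F[z]$. Put $J=\operatorname{ann}R'$. Acting on a basis embeds $B/J$ in a finite sum of shifts of $R'$, so $B/J$ is bounded.

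Choose $i$ with $RB_{\ge i}\subseteq R'$. Then $B_{\ge i}J$ kills $R$, and $J/B_{\ge i}J$ is finite-dimensional because $B$ is left noetherian. This proves the first assertion. It also shows that $RJ$ is finite-dimensional, so $RJ=0$ under the second hypothesis.

By 2.4, some test element $u$ has finite-dimensional cokernel on $R'$. It therefore acts invertibly on $R'[z^{-1}]$. The graded ring of $F[z^{\pm1}]$-linear operators on $R'[z^{-1}]$ has finite components, and conjugation by $u$ permutes the elements of each. So some power $u^j$ is central modulo $J$. If $RJ=0$, then $u^j$ acts as an endomorphism of $R$. Its kernel meets $R'$ trivially, so it is finite-dimensional, and hence zero. $\square$

**Lemma 4.2.** *Let $M$ be a small right $B$-module and $T$ a small left $B$-module. There is a test element $c\in B$ such that $M/Mc$ and $T/cT$ are bounded.*

**Proof.** Filter $M\otimes k$ and $T\otimes k$ by curves and bounded modules, and let $X$ be one of the curves. If $\Delta(X)_0=k$ or $\Delta(X)=\Delta(X)_0$, then every test element has bounded kernel on $X$ by Lemma 3.2. Otherwise, Proposition 3.3 gives a nonzero submodule $X'\subseteq X$ with nonzero annihilator.

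Let $I\ne0$ be the intersection of these finitely many annihilators. Then $I\cap B\neq0$. Indeed, $I\cap A_{F'}\ne0$ for some finite extension $F'$ of $F$, and the intersection of its Galois conjugates is nonzero and descends to $F$.

Apply 2.4 to $I\cap B$. The resulting element has bounded cokernel on both sides of $A/I$, hence on every $X'$, and hence on every $X$. $\square$

## 5 Special vectors.

**5.1.** Let $F$ be finite, let $M$ be a curve over $B$, and let $a$ be a test element. Put $T=B/Ba$. By Lemma 4.2 there are a test element $c$, of degree $m$ say, and an integer $E$ with

$$\dim(M/Mc)_n\le E,\qquad\dim(T/cT)_n\le E\qquad\text{for all }n. \tag{3}$$

Fix $l\geq 1$ with $\dim B_{lm}>2E(l+1)$. A nonzero vector is *special* if it is killed by some nonzero element of $B_{lm}$.

The set $B_{lm}$ is finite. So, by Lemma 3.2, *all special vectors lie in one finite-dimensional $\Delta$-subspace of $\overline M$.*

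**Lemma 5.2.** *Let $U\subseteq M$ be a nonzero submodule of lowest degree $n_0$. Suppose that $\dim\ker(c|(M/U)_n)\le E$ whenever $n+m\le n_0+lm$. Then every nonzero $v\in U_{n_0}$ is special.*

**Proof.** For $n$ in this range,

$$\dim U_{n+m}\le E+\dim(U_{n+m}\cap M_nc)\le E+\dim\{x\in M_n\mid xc\in U\}\le 2E+\dim U_n .$$

Starting from $U_{n_0-m}=0$, we get $\dim U_{n_0+lm}\le2E(l+1)$. Since $vB_{lm}\subseteq U_{n_0+lm}$, some nonzero element of $B_{lm}$ kills $v$. $\square$

**5.3.** We apply the lemma to two kinds of submodules.

(a) Call $U$ *saturated* if $M/U$ has no nonzero finite-dimensional submodule. If $U\neq0$ is saturated, then $M/U$ is bounded. By (2) and (3), the kernel of $c$ on $(M/U)_n$ has dimension at most $E$ for $n\gg0$. The injective endomorphism of Proposition 4.1 extends this bound to all $n$. So the nonzero vectors of lowest degree in $U$ are special.

(b) Let $\varphi$ be a linear form on $M_d$ which vanishes on $(Ma)_d$. Define a submodule $U^\varphi$ by

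$$U^\varphi_n=\{v\in M_n\mid\varphi(vB_{d-n})=0\},$$

and let $n(\varphi)$ be its lowest degree. The pairing $(v,b)\mapsto\varphi(vb)$ embeds $(M/U^\varphi)_n$ in $T_{d-n}^*$. It embeds the kernel of $c$ on this space in $(T/cT)_{d-n}^*$. So the nonzero vectors of lowest degree in $U^\varphi$ are special, provided that $d-n(\varphi)\ge lm$.

Now let $d\to\infty$ in a residue class modulo $s$ on which $\dim M_d$ is unbounded. Then $\dim M_d>\dim M_{d-\deg a}$ eventually, so nonzero forms $\varphi_d$ as above exist. Also $U^{\varphi_d}_{d-j}\ne0$ whenever $\dim M_{d-j}>\dim T_j$. Taking for $j$ any fixed multiple of $s$, we see that

$$d-n(\varphi_d)\longrightarrow\infty . \tag{4}$$

**Proposition 5.4.** *Let $M$ be a curve over a finite field $F$. Then $\Delta\neq\Delta_0$. If $\Delta_0=F$, then some nonzero submodule of $M$ has an injective endomorphism of positive degree.*

**Proof.** Let $M^\circ$ be the intersection of the nonzero saturated submodules of $M$. If $M^\circ\neq0$, then all its nonzero submodules have finite codimension in it, and we replace $M$ by $M^\circ$. Now make the choices of 5.1, with any $a$. We claim that every nonzero submodule $M'$ contains a special vector.

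Suppose $M^\circ=0$. Finite intersections of nonzero saturated submodules are nonzero and saturated. So there are nonzero saturated submodules of arbitrarily high lowest degree inside the saturation of $M'$. That saturation agrees with $M'$ in high degrees, and the claim follows from 5.3(a).

Suppose $M^\circ=M$, and take the forms $\varphi_d$ of 5.3(b). A given $v\ne0$ satisfies $vB\supseteq M_d$ for $d\gg0$, and then $v\notin U^{\varphi_d}$. Each $M_n$ is a finite set, so $n(\varphi_d)\to\infty$. By (4) we obtain special vectors of arbitrarily high degree, and these eventually lie in $M'$. This proves the claim.

In particular special vectors occur in infinitely many degrees. They span a finite-dimensional $\Delta$-space, so $\Delta\neq\Delta_0$.

If $\Delta_0=F$, the special vectors lie in finitely many orbits of the group of homogeneous units of $\Delta$. Finite intersections of nonzero submodules are nonzero, so one of these orbits meets every nonzero submodule of $M$. Take $v\in M$ in that orbit. Then $zv\in vB_+$ for some nonzero $z\in\Delta$, and $z$ is the required endomorphism of $vB$. $\square$

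**Proposition 5.5.** *Let $M$ be a curve over a finite field $F$. Then $\Delta_0\ne F$.*

**Proof.** Suppose $\Delta_0=F$. By Proposition 5.4 we may assume that $zM\subseteq M$ for some nonzero $z\in\Delta$ whose degree $h$ is a positive multiple of $s$.

Call a submodule $U$ *$z$-saturated* if it is saturated and, for $v\in M$, the conditions $v\in U$ and $zv\in U$ are equivalent. Let $M^\circ$ now be the intersection of the nonzero $z$-saturated submodules. If $M^\circ\ne0$, replace $M$ by $M^\circ$, which has no proper nonzero $z$-saturated submodule.

The module $M/zM$ is bounded. By Proposition 4.1 and 2.4, there is a test element $a$ such that $M/(zM+Ma)$ is finite-dimensional. Make the choices of 5.1 afresh, with this $a$.

The special vectors lie in finitely many orbits of the group $\langle z\rangle$, and each orbit has at most one element in $M\setminus zM$. Therefore

$$M\setminus zM\ \text{ contains only finitely many special vectors.} \tag{5}$$

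If $M^\circ=0$, there are nonzero $z$-saturated submodules of arbitrarily high lowest degree. Their nonzero lowest vectors are special by 5.3(a) and do not lie in $zM$. This contradicts (5).

So $M^\circ=M$. By the choice of $a$, the map $z:(M/Ma)_d\to(M/Ma)_{d+h}$ is surjective for $d\gg0$, and hence bijective for $d\gg0$. We can therefore choose the nonzero forms $\varphi_d$ of 5.3(b), for all large $d$ in one residue class modulo $h$, so that

$$\varphi_{d+h}(zx)=\varphi_d(x)\qquad(x\in M_d). \tag{6}$$

Write a nonzero lowest vector of $U^{\varphi_d}$ as $z^iv$ with $v\in M\setminus zM$. For large $d$ the vector $v$ is special, so by (5) the same $v$ occurs for infinitely many $d$. With $j=d-n(\varphi_d)$, equation (6) gives $\varphi_{\deg v+j}(vB_j)=0$. By (4), infinitely many of the forms $\varphi_d$ therefore vanish on $vB$.

Let $I=\operatorname{ann}(M/vB)$. By Proposition 4.1, $B/I$ is bounded, so $MI\ne0$. We have $MI\subseteq vB$ and $zMI\subseteq MI$. By (6), all the forms $\varphi_d$ vanish on $MI$.

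The vectors $x\in M$ such that $z^ixB_{\ge i}\subseteq MI$ for some $i$ span a nonzero $z$-saturated submodule, which must be $M$. As $M$ is finitely generated, there is one $i$ with $z^iM_d\subseteq MI$ for all $d\gg0$. Now (6) gives $\varphi_d=0$, a contradiction. $\square$

**Theorem 5.6.** *Every curve $M$ over $A$ satisfies $\Delta_0\ne k$ and $\Delta\ne\Delta_0$. Every small $A$-module has nonzero annihilator.*

**Proof.** Write $M=M_F\otimes_Fk$ with $F$ finite. Then $M_F$ is a curve. An element of $\Delta(M_F)$ maps some nonzero submodule of $M_F$ into $M_F$, and so gives an element of $\Delta(M)$ of the same degree. Nonscalar elements remain nonscalar. The first assertion thus follows from Propositions 5.4 and 5.5.

Bounded $A$-modules have nonzero annihilators by Proposition 4.1. By Proposition 3.3(ii), every small module now has a finite filtration whose factors have nonzero annihilators. The product of these annihilators is nonzero because $A$ is a domain. $\square$

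## 6 The function field.

A *divisor* is a prime ideal $P$ of $A$ such that $A/P$ is small and unbounded. Distinct divisors are incomparable, since every proper factor ring of $A/P$ is bounded by [GS] and (2).

We use two standard facts [MR, Ch. 13]. A division ring satisfying a polynomial identity is finite over its centre. A nonzero ideal of a prime PI ring contains a nonzero central element.

**Lemma 6.1.**

(i) *There are infinitely many divisors.*

(ii) *For each divisor $P$ there are a curve $M\subseteq A/P$, a function field $L$ in one variable over $k$, a graded subring $\Lambda=L[w^{\pm1}]$ of $\Delta(M)$ with $\deg w>0$, and a nonzero $\Lambda$–$A$-subbimodule $W\subseteq\overline M$ which is free of finite rank over $\Lambda$ and has annihilator $P$. In particular $A/P$ is PI.*

**Proof.** (i) Otherwise, choose a test element $b$ regular modulo every divisor. The annihilator $I$ of $A/bA$ is nonzero and lies in $bA$. By 2.4, left multiplication by $b$ has bounded cokernel on $A/I$. This cokernel is $A/bA$, contradicting (1).

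(ii) Every nonzero right ideal of $A/P$ has annihilator $P$, so none is bounded, by Proposition 4.1. Hence $A/P$ contains a curve $M$. By Theorem 5.6 and Proposition 3.3, we may take $W=\Delta M'$ of finite dimension over $\Delta$, with $0\ne M'\subseteq M$.

Moreover $\Delta_0$ is finite-dimensional over a subfield $k(y)$, so it is PI and finite over its centre $L$. As $L(y)$ is finite over both $k(y)$ and $L$, the field $L$ is a function field in one variable. Every $k$-automorphism of $L$ has finite order, since it is defined over a finite field. So some nonzero $w\in\Delta$ of positive degree centralizes $L$, and $\Delta$ is finite over $\Lambda=L[w^{\pm1}]$. $\square$

### 6.2. The generic element

Fix these data for every divisor $P$. For a test element $b$, let $f_P(b)\in\Lambda$ be the determinant of $b$ acting on $W$.

If $f_P(b)=0$, then $b$ kills a nonzero vector of $W$. Curves attached to different divisors are not isomorphic in $\mathcal C$, even up to shift, because their nonzero submodules have different annihilators. So Lemma 3.2 gives

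$$\#\{P\mid f_P(b)=0\}\le\gamma\deg b. \tag{7}$$

If $f_P(b)\ne0$, then $b$ acts injectively on the right module $A/P$, which embeds in a finite sum of shifts of $W$. So $b$ has bounded cokernel on $A/P$.

Thus one test element has bounded cokernel on $A/P$ for all but finitely many $P$, and by 2.4 a second one deals with the rest. Taking powers, we can fix a multiple $m$ of $s$ such that

- for every divisor $P$, some element of $A_m$ has bounded cokernel on $A/P$;
- $q:=\dim A_m>\gamma m+1$.

Let $b_1,\dots,b_q$ be a basis of $A_m$. Let $K$ be an algebraic closure of the rational function field $k(t_1,\dots,t_q)$, and put

$$a=\sum_it_ib_i\in A_K,\qquad G=A_K/aA_K .$$

Ranks can only drop under specialization, so $a$ has bounded cokernel on $(A/P)\otimes K$ for every divisor $P$. The filtration argument of 2.4 now shows:

$$a\text{ has bounded cokernel on every finitely generated }A_K\text{-module killed by a nonzero ideal of }A. \tag{8}$$

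**Lemma 6.3.** *For all but finitely many divisors $P$, there is a $k$-embedding $L\to K$ such that $a$ kills a nonzero vector of $K\otimes_LW$.*

**Proof.** Write $f_P(\sum t_ib_i)=g_P(t)w^j$, where $g_P\in L[t_1,\dots,t_q]$ is zero or homogeneous of positive degree.

Suppose that, for $\gamma m+1$ divisors, $g_P$ is an $L$-multiple of a polynomial over $k$. Since $q>\gamma m+1$, these polynomials have a common nonzero root in $k^q$. This contradicts (7).

So for almost all $P$, the polynomial $g_P$ has an irreducible factor $g$ which is not proportional to a polynomial over $k$. Irreducible polynomials over $k$ remain irreducible over $L$, so $gL[t]\cap k[t]=0$. The fraction field of $L[t]/(g)$ therefore contains $k(t)$. It has transcendence degree $q$ over $k$, so it embeds in $K$ over $k(t)$. For the induced embedding of $L$, the determinant of $a$ on $K\otimes_LW$ is zero. $\square$

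**Proposition 6.4.** *There is a curve $X$ over $A_K$ such that $X/Xa$ is unbounded.*

**Proof.** Let $r\geq1$, and take distinct divisors $P_1,\dots,P_r$ as in Lemma 6.3. Let $V_i=K\otimes_{L_i}W_i$, with $0\ne v_i\in V_i$ and $v_ia=0$. Shift the gradings so that every $v_i$ has degree $0$. Then

$$R=(v_1,\dots,v_r)A_K\subseteq V_1\oplus\dots\oplus V_r$$

is a bounded quotient of $G$.

Since $A/P_i$ is prime and PI, there are homogeneous elements $u_i\in A_+\cap\bigcap_{j\ne i}P_j$ with nonzero central image in $A/P_i$. Passing to powers, we may give them a common degree $l$. The element $u_i$ acts on $W_i$ as a nonzero $A$-endomorphism, hence injectively. Being $\Lambda_i$-linear, it is bijective on $W_i$, and so on $V_i$.

For every $j\ge1$, the vectors $(v_1,\dots,v_r)u_i^j$, $1\le i\le r$, are therefore independent elements of $R_{jl}$ killed by $a$. By (2), for $j\gg0$,

$$\dim(G/Ga)_{jl+m}\ge\dim(R/Ra)_{jl+m}\ge r .$$

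As $r$ is arbitrary, $G/Ga$ is unbounded. Now filter $G$ by curves and bounded modules. $\square$

**Theorem 6.5.** *Let $A$ be a noetherian connected graded domain of Gelfand–Kirillov dimension $3$ over $\overline{\mathbb F}_p$ which satisfies* (H). *Then $D(A)$ is finite-dimensional over its centre.*

**Proof.** Let $X$ be as in Proposition 6.4. We first show that every nonzero homogeneous $b\in A$ acts injectively on $\overline X$.

Suppose that $xb=0$ with $0\ne x\in\overline X$. Then $xA_K$ is killed by $\operatorname{ann}(A/bA)$, which is nonzero by Theorem 5.6. By (8), $a$ has bounded cokernel on the nonzero submodule $X\cap xA_K$ of $X$. The quotient by this submodule is bounded, so $X/Xa$ is bounded, a contradiction.

By (2), the kernel of $a$ on $X$ is unbounded. Lemma 3.2 shows that $\Delta(X)_0\ne K$. Choose $y\in\Delta(X)_0\setminus K$. By Proposition 3.3(i), $N=K(y)X$ is bounded over $K(y)$. By (H) we can fix $n$ such that the spaces $N_{n+js}$, $j\geq0$, all have the same nonzero dimension over $K(y)$.

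Every nonzero $b\in A_{js}$ then maps $N_n$ bijectively onto $N_{n+js}$. Every element of $D(A)$ can be written with such a denominator. It follows that $N_n$ is the whole degree $n$ component of the localization of $N$ at the nonzero homogeneous elements of $A$.

So $N_n$ is a nonzero $K(y)$–$D(A)$-bimodule of finite dimension over the field $K(y)$. Hence $D(A)$ embeds in a matrix algebra over $K(y)$. It satisfies a polynomial identity, and is therefore finite over its centre. $\square$

## 7 Examples.

Property (H) says that the Hilbert series of finitely generated modules are rational, with all their nonzero poles among the $s$th roots of unity.

### 7.1. Surfaces in noncommutative projective spaces

Let $S$ be a noetherian connected graded algebra of finite global dimension. By [SZ], its Hilbert series is $1/f(t)$, where all roots of the polynomial $f$ are roots of unity. Finite free resolutions show that $f$ is a common denominator for the Hilbert series of all finitely generated $S$-modules. So $S$ and its graded factors satisfy (H).

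**Corollary 7.2.** *Let $S$ be a noetherian connected graded algebra of finite global dimension over $\overline{\mathbb F}_p$, for example a noetherian Artin–Schelter regular algebra of any dimension. If a graded factor $A$ of $S$ is a domain of Gelfand–Kirillov dimension $3$, then $D(A)$ is finite over its centre.*

### 7.3. Finite extensions and normal elements

Property (H) passes from a graded algebra to any graded overring which is finitely generated over it as a module on both sides.

It also passes from $A/gA$ to $A$ when $g$ is a normal element of degree $d>0$. Indeed, the kernel and cokernel of $g$ on a module $M$ are $A/gA$-modules, and their Hilbert series determine $(1-t^d)\sum_n\dim M_n\,t^n$. Theorem 6.5 applies to all noetherian domains of dimension $3$ obtained from the algebras of 7.1 by these operations.

**Remark 7.4.** *The conclusion of Theorem 6.5 fails over every field which is not algebraic over a finite field. Such a field contains an element $\lambda$ of infinite multiplicative order. The algebra generated by $x,y$ and a central element $z$, with $xy=\lambda yx$, satisfies all the other hypotheses, and its function field is infinite-dimensional over its centre.*
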